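\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Instanton Corrections on Compact HyperK\"ahler Manifolds and the Gaiotto--Moore--Neitzke Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\to\mathbb P^n$ be a Lagrangian fibration of a compact hyperK\"ahler manifold, of any dimension and with arbitrary singular fibres. We prove that, near every smooth fibre, Yau's metric with small fibres is given exactly by the integral equation of Gaiotto, Moore and Neitzke. The coefficients of the equation are unique, grow at most exponentially, and satisfy the Kontsevich--Soibelman wall-crossing formula. As a corollary, the exact exponential rate of convergence to the semi-flat metric is given by a relative period of the holomorphic symplectic form.
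\end{abstract}

\section{Introduction}

Yau's theorem provides Ricci-flat metrics but no formula for them. For a manifold fibred by small tori, Strominger, Yau and Zaslow \cite{SYZ} predicted that the metric is an explicit semi-flat metric plus corrections from holomorphic discs with boundary on the fibres. In the hyperK\"ahler case, Gaiotto, Moore and Neitzke \cite{GMN} proposed an exact form for the corrections. A relative class $\gamma$ with boundary on a fibre $X_u$ has a central charge $Z_\gamma=\int_\gamma\Omega$ and should carry a number $a(\gamma;u)$. These numbers should obey the wall-crossing formula of Kontsevich and Soibelman \cite{KS1}, and the metric should be obtained from them by solving a nonlinear integral equation.

This proposal is a main motivation for Lin's reduced open Gromov--Witten invariants, which count discs in the twistor family. For elliptic K3 surfaces with nodal fibres they satisfy the expected wall-crossing formula \cite{L3}, and for rigid boundary conditions they satisfy the expected multiple cover formula \cite{L2}. Lin \cite{L1} points out the underlying open problem: to show that the metric of an abelian fibred hyperK\"ahler manifold, especially a compact one, really has this form.

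Gross and Wilson \cite{GW} approximated the metric up to an exponentially small error on K3 surfaces with $24$ nodal fibres, and Chen, Viaclovsky and Zhang \cite{CVZ} treated the other Kodaira fibres. In higher dimensions, convergence to a semi-flat limit away from the singular fibres is known \cite{To,GTZ,HT,TZ}. Kachru, Tripathy and Zimet \cite{KTZ} gave a physical argument for the integral equation on K3 surfaces, including the exponential bound needed for its convergence. Garza \cite{Ga} and Fredrickson and Zimet \cite{FZ} studied the equation rigorously for local models. Fu, Xiao and Yau \cite{FXY} give convergent expansions of certain K3 metrics by a different method, a recursion with Green operators. Carrying out the proposal directly in higher dimensions would require model metrics along every stratum of the discriminant, and the singular fibres have not even been classified.

In this paper we prove that the metric has the predicted form for every Lagrangian fibration of a compact hyperK\"ahler manifold over $\mathbb P^n$ (Theorem \ref{main}). In particular, the base carries a canonical nonzero wall-crossing structure, of the kind expected in \cite{KS2}. Scale the metric $\omega_R$ so that the fibres have size one and the base has size $R$. One consequence is that, for generic $u$,
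\begin{align*}
\lim_{R\to\infty}\frac1R\log\sup_{X_u}|\omega_R-\omega_R^{sf}|=-2\min\{|Z_\gamma(u)|:a(\gamma;u)\ne0\}.
\end{align*}
The coefficients are constructed as Stokes constants. We do not prove that they are rational, or that they equal counts of discs (see Remark \ref{last}).

The proof uses no model for the singular fibres. By the Torelli theorem, a member of the twistor family depends only on its period, and near the limit this dependence is periodic under a lattice. We construct Darboux charts that depend holomorphically and periodically on the period. Their transition maps are then convergent Laurent series with constant coefficients, and factoring them gives the numbers $a(\gamma;u)$. The remaining point is to control these charts along an entire twistor line, up to its poles. We do this by moving each member of the twistor family to the equator of a more collapsed metric. The relation between stability data and gluings of tube domains is due to Kontsevich and Soibelman \cite{KS3}.

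Section 2 sets up the integral equation, states the theorem and proves the basic estimate. Section 3 constructs the periodic family and its Darboux charts. Section 4 defines the coefficients, proves the theorem and computes the leading correction.

\section{Lagrangian Fibrations and the Twistor Family}

\subsection{HyperK\"ahler Geometry and the Central Charge}

Let $X$ be a simply connected compact K\"ahler manifold of dimension $2n$ with $H^{2,0}(X)$ spanned by a symplectic form $\Omega$. Let $\pi:X\to B=\mathbb P^n$ be a Lagrangian fibration. We assume neither projectivity nor a section. Write $B_0$ for the set of regular values, $\eta$ for the Fubini--Study form, $f=[\pi^*\eta]$ for the pullback of the hyperplane class, and $q$ for the Beauville--Bogomolov form.

Restriction of $H^2(X,\R)$ to a smooth fibre has rank one and kernel $f^\perp$ \cite{Mat}. Fix a K\"ahler class $\kappa$, scaled to restrict to $2\pi$ times an integral class. Scale $q$ so that $q(\kappa,f)=1$, and put $g=\kappa-\frac12q(\kappa)f$. For large $R$ let $\omega=\omega_R$ be the Ricci-flat K\"ahler form in the class $g+R^2q(\Omega,\bar\Omega)f$. Then
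\begin{align}
\varpi_\zeta=\frac R\zeta\,\Omega+i\omega+R\zeta\,\bar\Omega,\qquad\zeta\in\C^*,
\end{align}
are the holomorphic symplectic forms of the twistor family.

Let $U\subset B_0$ be a small ball and $\Lambda=H_1(X_u,\Z)$. The space $\Lambda_\R$ has the complex structure $J$ of $X_u$ and the symplectic form $\langle v,w\rangle=\kappa(v,w)/2\pi$. Fix a rational symplectic basis $v_1,w_1,\dots,v_n,w_n$. The torus $T=\Lambda_\R/\Lambda$ acts holomorphically on $X_U=\pi^{-1}(U)$ by translations and preserves $\Omega$. Write $\xi_v$ for its vector fields and $\Av$ for the average over $T$.

For a class $\gamma\in H_2(X,X_u;\Q)$ with zero image in $H_2(B,u;\Q)$, the \emph{central charge} $Z_\gamma=\int_\gamma\Omega$ is a holomorphic function on $U$. Let $\Gamma_\Q$ be the space of these classes modulo those with $Z_\gamma\equiv0$. Its elements are called \emph{charges}, and we fix a norm on it. The boundary map $\partial:\Gamma_\Q\to\Lambda_\Q$ is onto, and
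\[
dZ_\gamma=dZ_{\partial\gamma},\qquad\text{where } dZ_v:=-\iota_{\xi_v}\Omega .
\]
We write $\langle\gamma,\gamma'\rangle=\langle\partial\gamma,\partial\gamma'\rangle$. Call $u$ \emph{generic} if the following hold for all charges with nonzero boundary:
\begin{enumerate}
\item if $Z_\gamma(u)\overline{Z_{\gamma'}(u)}$ is real, then $\partial\gamma$ and $\partial\gamma'$ are proportional;
\item if $\partial\gamma=\partial\gamma'$ and $|Z_\gamma(u)|=|Z_{\gamma'}(u)|$, then $\gamma=\gamma'$.
\end{enumerate}
This excludes countably many proper real analytic subsets.

Define multivalued angle functions $\theta_v$, linear in $v$, by $d\theta_v=-\iota_{\xi_v}\Av\omega$. These differentials do not depend on $R$, since changing $R$ changes $\Av\omega$ by a form pulled back from $U$. Fix the additive constants and put
\begin{align}\label{sf}
L_\gamma=\frac{RZ_\gamma}\zeta+i\theta_{\partial\gamma}+R\zeta\bar Z_\gamma,\qquad
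\varpi^{sf}_\zeta=\frac1{2\pi i}\sum_k dL_{v_k}\wedge dL_{w_k}.
\end{align}
Here and below we use that $dL_\gamma$ depends only on $\partial\gamma$. The coefficient of $\zeta^0$ in $\varpi_\zeta^{sf}$ is $i\omega^{sf}$, where $\omega^{sf}$ is the \emph{semi-flat} K\"ahler form.

\subsection{The Integral Equation}

\begin{definition}\label{spec}
A \emph{spectrum} at a generic point $u$ is a collection of complex numbers $a(\gamma)$, $\partial\gamma\neq0$, with $a(-\gamma)=\overline{a(\gamma)}$. It is required to be supported on a lattice $\Gamma\subset\Gamma_\Q$ with $\langle\partial\Gamma,\Lambda\rangle\subset\Z$, and to satisfy
\begin{align}\label{bounds}
|\gamma|\le C|Z_\gamma(u)|,\qquad |a(\gamma)|\le e^{C|Z_\gamma(u)|}\qquad\text{whenever }a(\gamma)\ne0 .
\end{align}
\end{definition}

Let $\ell_\gamma=-\R_{>0}Z_\gamma(u)$, oriented from $0$ to $\infty$. The equation of \cite{GMN} is
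\begin{align}\label{gmn}
\cX_\gamma=\exp(L_\gamma+I_{\partial\gamma}),\qquad
I_v(\zeta)=\frac1{4\pi i}\sum_\gamma a(\gamma)\langle v,\partial\gamma\rangle\int_{\ell_\gamma}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\,\cX_\gamma(\zeta').
\end{align}
We consider it at each point of $X_{U'}$, for a small neighbourhood $U'$ of $u$. The coefficients and contours stay fixed as the point varies.

\begin{lem}\label{contr}
For large $R$, iteration of \eqref{gmn} from $I=0$ converges to a solution that is smooth on $X_{U'}$ and is $O(e^{-cR})$ with all derivatives. It is the only solution whose $C^{1/2}$ norm in $\log|\zeta|$ is at most $1$ on every ray. The limit $I_v(0)$ exists and is real.
\end{lem}

\begin{proof}
Put $\rho=|\zeta|+|\zeta|^{-1}$. By \eqref{bounds}, $\re L_\gamma\le-\frac12R\rho|Z_\gamma(u)|$ on $\ell_\gamma$ if $U'$ is small. Charges on the same ray have zero pairing, so $\cX_\gamma$ is unambiguous on $\ell_\gamma$. By the Plemelj--Privalov theorem, the integral in \eqref{gmn} has $C^{1/2}$ norm at most $C\|\rho\cX_\gamma\|_{C^{1/2}(\ell_\gamma)}$ on every ray. So on the unit ball the right side and its derivative with respect to $I$ are bounded by $\sum_{\gamma\neq 0} e^{(C-cR)|\gamma|}$. The same bound holds for derivatives on $X_{U'}$, and the contraction principle applies. Uniqueness gives $\overline{I(-1/\bar\zeta)}=-I(\zeta)$, while the kernel gives $I(\infty)=-I(0)$. Hence $I(0)$ is real.
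\end{proof}

Let $\Phi$ be the fibre-preserving diffeomorphism of $X_{U'}$ defined by
\begin{align}\label{Phi}
\theta_v\circ\Phi=\theta_v+I_{Jv}(0).
\end{align}
Let $\mathcal K_\gamma^a$ be the transformation $Y_\mu\mapsto Y_\mu+a\langle\mu,\gamma\rangle e^{Y_\gamma}$ of $\Hom(\Gamma,\C/2\pi i\Z)$.

\begin{thm}\label{main}
For every generic $u\in B_0$ there is a unique spectrum $a(\gamma;u)$, independent of $R$, such that for all large $R$
\begin{align}\label{metric}
\Phi^*\varpi_\zeta=\frac1{2\pi i}\sum_kd\log\cX_{v_k}\wedge d\log\cX_{w_k}\qquad\text{on }X_{U'}.
\end{align}
It has the following properties.
\begin{enumerate}
\item The lattice, the constant in \eqref{bounds}, the radius of $U'$ and the lower bound on $R$ can be chosen uniformly for generic $u$ near any $u_0\in B_0$. Thus \eqref{metric} describes $\omega_R$ over any compact subset of $B_0$.
\item (Wall-crossing formula.) Let $u_0\in B_0$, and let $\Sigma$ be a sector of angle less than $\pi$ whose boundary contains no nonzero $Z_\gamma(u_0)$. Let $A_\Sigma(u)$ be the formal composition of the $\mathcal K_\gamma^{a(\gamma;u)}$ with $Z_\gamma(u)\in\Sigma$, applied in order of increasing argument. Then each coefficient of $A_\Sigma(u)$ is the same for all generic $u$ close enough to $u_0$.
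\item The spectrum is not zero.
\end{enumerate}
\end{thm}

Changing the additive constants of the $\theta_v$ multiplies the spectrum by a unitary character, so we may choose them as we like. The proof is completed in Section 4.

\subsection{The Collapsing Estimate}

A holomorphic section over $U$ identifies $X_U$ with $U\times T$. Call a function or tensor depending on $R$ \emph{negligible} if its coefficients extend holomorphically to a fixed complex neighbourhood of $U\times T$ and are $O(e^{-cR})$ there. We allow $U$, the neighbourhood and $c>0$ to shrink finitely many times.

\begin{prop}\label{collapse}
The difference $\varpi_\zeta-\varpi_\zeta^{sf}$ equals $i(\omega-\omega^{sf})$ and is negligible. If $\alpha$ is an $\omega$-harmonic $2$-form whose class is $O(R^C)$, then $\alpha-\Av\alpha$ is negligible. The estimates are uniform in compact smooth families of $(X,\pi,\Omega,\kappa,U)$.
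\end{prop}

\begin{proof}
The first two steps follow \cite{To,GTZ}. We give them because we need uniformity.

\emph{Step 1.} Write $\omega=\kappa_0+\lambda\pi^*\eta+i\partial\db\varphi$, with $\kappa_0$ a fixed K\"ahler form, $\lambda\asymp R^2$ and $\sup\varphi=0$. The normalized volume form is independent of $R$, so $|\varphi|\le C\lambda$ by \cite{EGZ,DP}. The constant depends only on an $L^p$ bound for the density and on Skoda's integrability constants \cite{DGG}, and these are uniform in the family.

Let $e=\tr_\omega\pi^*\eta$. The Chern--Lu inequality gives $\Delta\log e\ge-Ce$, and $\Delta\varphi=2n-\tr_\omega\kappa_0-\lambda e$. The maximum principle for $\log e-A\varphi/\lambda$, with $A$ large, gives $e\le C/\lambda$. Contraction with $R\Omega$ is a constant multiple of an isometry, so $|\xi_v|_\omega=CR|dZ_v|_\omega\le C$ over $U$. Hence $\omega$ is bounded on the fibres, and therefore $\psi=\varphi-\Av\varphi$ is bounded.

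Restricting the positive form $\Av\omega$ to the section gives $i\partial\db\Av\varphi\ge-C\lambda\eta$. Thus $\Delta\psi\le C-\tr_\omega\kappa_0$. Also $\Delta\log\tr_\omega\kappa_0\ge-C\tr_\omega\kappa_0$. A cutoff function $\chi$ on the base satisfies $|\nabla\chi|^2+|\Delta\chi|\le Ce$. The maximum principle for $\log(\chi^2\tr_\omega\kappa_0)-A\psi$ now bounds $\tr_\omega\kappa_0$ over a smaller ball. Comparing volume forms, $\omega$ is uniformly equivalent to $\kappa_0+R^2\pi^*\eta$ there.

\emph{Step 2.} The universal cover of $X_U$ is $U\times\C^n$, with holomorphic coordinates in which $\Omega^n$ is constant. Divide the fibre coordinates by $R$. On a fixed polydisc, $R^{-2}\omega$ is then uniformly equivalent to the Euclidean metric and has constant determinant. The Calabi--Evans--Krylov estimates bound all its derivatives. By analytic elliptic regularity \cite[Chapter 6]{Mo}, it extends with uniform bounds to a fixed complex neighbourhood.

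In the original angles, $\omega$ therefore extends to a strip of width $cR$ with bound $R^C$. Its Fourier mode $k$ is $O(R^Ce^{-cR|k|})$, so $\omega-\Av\omega$ is negligible. The same argument applies to $\alpha$. Indeed, it solves a linear elliptic system with uniformly analytic coefficients on the polydisc, and its $L^2$ norm is $O(R^C)$ by the Hodge--Riemann relations.

\emph{Step 3.} Let $|\zeta|=1$. Both $\varpi_\zeta$ and $\varpi^{sf}_\zeta$ have rank $2n$ and are nondegenerate on the span of the $\xi_v$. Such a form is a rational function of its contractions with the $\xi_v$. These contractions equal $-dL_v$ up to negligible terms, so $\varpi_\zeta-\varpi_\zeta^{sf}$ is negligible. Its coefficients of $\zeta^{\pm1}$ and $\zeta^{\pm2}$ are powers of $R$ times forms independent of $R$. Hence they vanish.
\end{proof}

\section{Darboux Charts on a Periodic Family}

\subsection{Twisting the Fibration}

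Let $V=\langle f,g\rangle^\perp\cong f^\perp/\R f$, with the rational structure of the quotient. Put $Z_0=[\Omega]$, and let $\Pi\subset V$ be the plane spanned by its real and imaginary parts. Let $W$ be the smallest rational subspace of $V$ containing $\Pi$. It is nondegenerate, because $\Pi^\perp$ is negative definite in $V$. A rational functional kills $Z_0$ exactly when it kills $W$, so there is an exact sequence
\begin{align}\label{seq}
0\to W_\Q^*\to\Gamma_\Q\to\Lambda_\Q\to0 .
\end{align}
For $b\in V$ let $E_b(x)=x+q(x,f)b-q(x,b)f-\frac12q(b)q(x,f)f$. These isometries fix $f$ and satisfy $E_bE_{b'}=E_{b+b'}$.

We use the following known results, together with the local Torelli theorem.
\begin{enumerate}
\item[(T1)] A parallel transport Hodge isometry that takes a K\"ahler class to a K\"ahler class is induced by an isomorphism. The monodromy group has finite index in the orthogonal group of $H^2(X,\Z)$. The automorphisms acting trivially on $H^2$ form a finite group \cite{V1,Mar}.
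\item[(T2)] The fibration extends over the small deformations of $X$ on which $f$ has type $(1,1)$ \cite{Mat}.
\item[(T3)] For $s\in\C$, the form $\Omega_s=\Omega+s\pi^*\eta$ is holomorphic symplectic for a complex structure $J_s$ in which $\pi$ is still a Lagrangian fibration \cite{V2}. Every $J_s$ is K\"ahler \cite{SV}.
\item[(T4)] A $(1,1)$-class in the positive cone that is positive on all curves is K\"ahler \cite{Bo}.
\end{enumerate}

\begin{prop}\label{family}
Let $\mathcal D$ be a small ball around $Z_0$ in an affine slice of the quadric $\{q=0\}\subset V_\C$. There is a smooth family of marked Lagrangian fibrations $(X_{Z,b},\Omega_{Z,b})$ over $\mathcal D\times W$, equal to $(X,\Omega)$ at $(Z_0,0)$, with the following properties.
\begin{enumerate}
\item $[\Omega_{Z,b}]=E_bZ$, and $E_bg+\lambda f$ is K\"ahler for all $\lambda\ge\lambda_0$.
\item For fixed $Z$, the bases are identified so that the central charges do not depend on $b$.
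\item A lattice of full rank in $2\pi W_\Q$ acts on the family, covering the translations of $b$. It preserves the symplectic forms and the K\"ahler classes in (1), and acts trivially on the bases.
\end{enumerate}
\end{prop}

\begin{proof}
Call $(Z,b)$ admissible if there is a fibration with class $f$, in the marked deformation class of $X$, that satisfies (1) for large $\lambda$. Admissibility is open by (T2). By (T1), $E_b$ is a monodromy operator for $b$ in a lattice in $2\pi W_\Q$. Changing the marking shows that admissibility is invariant under this lattice.

For $Z=Z_0$ it is also invariant under translation by $p\in\Pi$. Start from an admissible $(Z_0,b)$ with K\"ahler form $\kappa_0$, and take $s=-q(Z_0,p)$ in (T3). Then $[\Omega_s]=E_{b+p}Z_0$. Up to a multiple of $f$, the $(1,1)$-class $E_{b+p}g$ is represented by $\kappa_0+\lambda\pi^*\eta+\re(c\Omega_s)$ for some $c\in\C$. Since $(J_s-J_0)y$ is vertical and has length at most $C|d\pi(y)|$, this form tames $J_s$ for large $\lambda$. Its class is then K\"ahler by (T4).

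The image of $\Pi$ is dense in the quotient of $W$ by the lattice. A nonempty open subset of this torus that is invariant under $\Pi$ is the whole torus. So all of $\{Z_0\}\times W$ is admissible, and by compactness so is $\mathcal D\times W$, with a uniform $\lambda_0$.

By (T1) and local Torelli, the local families are unique up to a finite, locally constant group of automorphisms. They therefore glue over the contractible space $\mathcal D\times W$, uniquely up to isomorphism. The lifts of the lattice translations form an extension of the lattice by a finite group. We pass to a free abelian subgroup of finite index.

A change of $b$ changes $E_bZ$ by a multiple of $f$. By local Torelli it is locally the deformation in (T3). This fixes the base and the central charges, because our relative classes have degree zero over $B$. The central charges include local coordinates on $B_0$, so these identifications are compatible. This gives (2).

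For each $Z$, the lattice now acts on $B$ through the group $G$ of projective transformations preserving $B_0$ and the lattice of forms $dZ_v$, $v\in\Lambda$. This group preserves the finite, absolutely continuous measure $\pi_*(\Omega\wedge\bar\Omega)^n$, so it is compact. For $y$ in its Lie algebra, $v\mapsto dZ_v(y)$ is a monodromy invariant class in $H^1(X_u,\C)$. It vanishes by the global invariant cycle theorem, since $H^1(X)=0$. So $G$ is finite. Pass to a sublattice acting trivially for $Z=Z_0$. A continuous family of finite order elements of $PGL_{n+1}$ through the identity is constant, so it acts trivially for all $Z$.
\end{proof}

From now on we restrict to $Z\in W_\C$ and absorb $R$ into $Z$. A parameter is a pair $(Z,b)$ with $Z=cZ'$, where $Z'\in\mathcal D\cap W_\C$ and $R=|c|$ is large. We give $X_{Z',b}$ the symplectic form $\Omega=c\,\Omega_{Z',b}$ and the Ricci-flat form $\omega$ in the class $E_bg+q(Z,\bar Z)f$. The original metric corresponds to $(RZ_0,0)$. By (3), Proposition \ref{collapse} holds uniformly on this family. The form $\varpi=\Omega/\zeta+i\omega+\zeta\bar\Omega$ has class
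\begin{align}\label{period}
[\varpi]=ig+t+\tfrac i2q(t)f,\qquad t=Z/\zeta+ib+\zeta\bar Z\in W_\C .
\end{align}

Let $M$ be the union of the smooth fibres near a fixed $u_0\in B_0$, over all parameters, divided by the lattice in (3). We define coordinates on $M$ by periods. Choose integral relative classes $\gamma_1,\dots,\gamma_{2n}$ of degree zero whose boundaries are a common multiple of the symplectic basis. They split \eqref{seq}. For $x$ in the universal cover of $M$, let $C_a(x)$ be a chain in the class $\gamma_a$, varying continuously with $x$, whose boundary is the orbit of $\xi_{\partial\gamma_a}$ through $x$. Put
\[
\Theta_{\gamma_a}(x)=\int_{C_a(x)}\omega,\qquad\Theta_\beta=\beta(b)\quad(\beta\in W^*),\qquad
\hat L_\gamma=Z_\gamma/\zeta+i\Theta_\gamma+\zeta\bar Z_\gamma,
\]
extended linearly in $\gamma$. Then $\hat L$ restricts to $t$ on $W^*$, and $\hat L_{\gamma_a}=\int_{C_a}\varpi$.

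We normalize the angles by $\Av(\Theta_{\gamma_a}-\theta_{\partial\gamma_a})=0$. This does not depend on $R$, because for every function $h$
\begin{align}\label{BC}
\int_{C_a}\pi^*\eta=0,\qquad \Av\int_{C_a(x)}i\partial\db h=0 .
\end{align}
Indeed, by Stokes' theorem the second expression is a multiple of the average of $(J\xi_{\partial\gamma_a})h$. By Proposition \ref{collapse}, $\Theta_{\gamma_a}-\theta_{\partial\gamma_a}$ is negligible.

A loop in a fibre, or an element of the lattice, changes $C_a$ by a closed cycle $\beta$ with $f\cdot\beta=0$. By (2) and (3), every $Z\in\mathcal D$ vanishes on $\beta$. So $\beta$ kills $f^\perp$ and is rationally a class in the fibre. Thus $\int_\beta\omega$ is a constant in $2\pi\Q$. It follows that $(Z,\Theta)$ identifies $M$ with the product of its base and a torus $\Hom(\Gamma,\R/2\pi\Z)$, where $\Gamma\subset\Gamma_\Q$ is a lattice with $\langle\partial\Gamma,\Lambda\rangle\subset\Z$. This is the lattice of Theorem \ref{main}.

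\subsection{The Harmonic Connection}

The family of compact manifolds has a unique connection for which the derivatives of $\Omega$ and $\omega$ are harmonic. To see this, write a variation of the three K\"ahler classes as the sum of a scaling, a rotation and three further variations. Each of the latter moves one class orthogonally to all three and fixes the other two. It is realized with the corresponding complex structure fixed. The derivative of the Ricci-flat form is then a closed $(1,1)$-form of trace zero, hence harmonic. By local Torelli and Calabi's uniqueness theorem, any variation with the same classes differs from this one by a Lie derivative. The connection is unique because there are no Killing fields.

Extend the connection trivially in $\zeta$. Write $\hat\nu$ for the lift of a complex tangent vector $\nu$ to the space of $(Z,b,\zeta)$. If $dt(\nu)=0$, the derivative of $\varpi$ along $\hat\nu$ is harmonic, and it is exact by \eqref{period}. Therefore
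\begin{align}\label{pres}
\hat\nu\text{ preserves }\varpi\quad\text{whenever }dt(\nu)=0 .
\end{align}
Two lifts preserving $\varpi$ differ by a vector field of type $(0,1)$, since there are no nonzero holomorphic $1$-forms.

\begin{lem}\label{drift}
Let $|\nu|'$ be the length of the $(Z,b)$-component of $\nu$ modulo the directions that multiply $Z$ by a scalar.
\begin{enumerate}
\item If $dt(\nu)=0$, then $\hat\nu\hat L_{\gamma_a}$ is $\rho|\nu|'$ times a negligible function, where $\rho=|\zeta|+|\zeta|^{-1}$.
\item If $|\zeta|=1$ and $|\nu|\le1$, then $\hat\nu\hat L_{\gamma_a}$ is the sum of a negligible function and a $T$-invariant function of size $O(R^C)$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $\nu$ be real of length at most one, and put $N=\hat\nu-\Av\hat\nu$ on $M$. Let $\alpha$ be the derivative of $\Omega$ along $\hat\nu$. Since $\Omega$ is $T$-invariant,
\[
d(\iota_N\Omega)=\alpha-\Av\alpha .
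\]
The right side is negligible by Proposition \ref{collapse}. Cartan's formula, applied to each nonzero Fourier mode, gives a negligible primitive $\sigma$ of average zero. So $\iota_N\Omega=\sigma+dh$ with $\Av h=0$. The left side has type $(1,0)$, so $\db h=-\sigma^{0,1}$. On the fibres, $\db$ multiplies the mode $k$ by a covector of length at least $c|k|$. Hence $h$ and $N$ are negligible. In the scaling directions $\alpha$ is a multiple of $\Omega$, and the same argument gives $N=0$. By linearity, $N$ is in general $|\nu|'$ times a negligible field.

The averaged lift takes orbits to orbits. Relative to the connection, the point $y$ of $\partial C_a(x)$ therefore moves with velocity $N(x)-N(y)$, where $N(x)$ is translated to $y$. If $\dot\varpi$ is the derivative of $\varpi$ along $\hat\nu$, then
\[
\hat\nu\hat L_{\gamma_a}(x)=\int_{C_a(x)}\dot\varpi+\int_{y\in\partial C_a(x)}\iota_{N(x)-N(y)}\varpi .
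\]
With \eqref{pres}, this proves (1).

In (2), the class of $\dot\varpi$ lies in $f^\perp$, so the first integral is single-valued on the fibres. It differs from its average by a negligible function, by Proposition \ref{collapse}. The form $\dot\varpi$ is a combination of $\Omega$, $\bar\Omega$ and a closed $(1,1)$-form. By \eqref{BC}, in computing the average we may replace the last by any cohomologous $(1,1)$-form. The complex manifolds vary in a compact family, so the average is $O(R^C)$.
\end{proof}

\subsection{Construction of the Charts}

For $y$ in a conic neighbourhood of $\Pi\setminus0$ in $W$, choose an isotropic vector $Z(y)$ with $2\re Z(y)=y$. We take it smooth, odd and homogeneous in $y$, and lying in $\C^*Z_0$ for $y\in\Pi$. For example, rotate the projection of $y$ to $\Pi$ by a right angle and apply the Gram--Schmidt process to obtain the imaginary part.

Restrict the family to the parameters $(Z(y),b,\zeta=-1)$. On this slice $t=-y+ib$ is a coordinate. The family of complex manifolds defined by $\varpi$ is locally part of a Kuranishi family, so its total space is a complex manifold. By \eqref{pres} and the sentence after it, its $(0,1)$-vectors are spanned by those of the fibres and the $\hat\nu$ with $dt(\nu)=0$.

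Let $\mathcal N$ be the part of $M$ over the slice, and put
\[
m_\vartheta(\gamma)=\re(e^{-i\vartheta}Z_\gamma(u_0)).
\]
The map $\hat L=-\mathbf x+i\Theta$, where $\mathbf x=2\re Z\in\Hom(\Gamma,\R)$, identifies $\mathcal N$ smoothly with a tube domain in $\Hom(\Gamma,\C/2\pi i\Z)$. Its base is a conic neighbourhood of the punctured plane $\{rm_\vartheta\}$, truncated to large $|\mathbf x|$. The map $\hat L\mapsto-\overline{\hat L}$ is an antiholomorphic involution of $\mathcal N$. A \emph{tube over an arc} will mean the tube over a truncated conic neighbourhood of the vectors $rm_\vartheta$ with $\vartheta$ in that arc.

\begin{prop}\label{charts}
On a tube over any closed arc of length less than $\pi$, there is a holomorphic chart $Y$ of $\mathcal N$, with values in $\Hom(\Gamma,\C/2\pi i\Z)$, such that
\begin{enumerate}
\item $Y$ restricts to $t$ on $W^*$, and $Y-\hat L=O(e^{-c|\mathbf x|})$;
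\item $\varpi=\frac1{2\pi i}\sum_kdY_{v_k}\wedge dY_{w_k}$ for fixed $t$;
\item $Y_{\gamma_a}(x)=\int_{C'_a(x)}\varpi$, where $C_a'(x)$ is obtained from $C_a(x)$ by moving its boundary to the nearby straight circle through $x$ in the chart $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
We have estimates for only one derivative in the parameters. So we use a Newton scheme, similar to Webster's \cite{We}, whose nonlinear terms involve only derivatives in the fibre angles $\Theta_a=\Theta_{\gamma_a}$.

Let $\db$ be the standard operator of the coordinates $(t,\hat L_{\gamma_a})$. Since $t$ is holomorphic, the $(0,1)$-vectors of $\mathcal N$ are spanned by fields $\db_k+\sum_aA_k^a\,\partial/\partial\Theta_a$. By Proposition \ref{collapse} and Lemma \ref{drift}, $A$ is negligible. Here part (2) of the lemma bounds the multiple of the fibrewise $(0,1)$-vectors that must be subtracted from $\hat\nu$. Thus $A$ is holomorphic in the $\Theta_a$ on a fixed strip, and is $O(e^{-c|\mathbf x|})$ there. Integrability reads
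\begin{align}\label{MC}
\db A+\tfrac12[A,A]=0 ,
\end{align}
where the bracket is that of vector fields in the $\Theta_a$.

Take a convex truncated cone $\mathcal C$ over the arc, and a linear function $l$ comparable to $|\mathbf x|$ on it. Expanding in Fourier modes for $T$, use the norm
\[
\|A\|=\sum_ke^{\sigma|k|}\sup_{\mathbf x\in\mathcal C}e^{cl}|A^{(k)}| .
\]
Let $\|\cdot\|'$ be the norm obtained by decreasing $\sigma$ and $c$ by $O(\delta)$ and removing an $O(\delta)$-neighbourhood of $\partial\mathcal C$.

Apply H\"ormander's theorem \cite{Ho} on the convex tube with the strictly plurisubharmonic weight $-2cl+\delta\sqrt{1+|\mathbf x|^2}$. Together with interior elliptic estimates, it shows that the minimal solution of $\db F=G$, for a closed $(0,1)$- or $(0,2)$-form $G$, satisfies $\|F\|'\le C\delta^{-C}\|G\|$. We use here that the minimal solution commutes with $T$, so the estimate applies to each mode. Solve successively
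\[
\db F=-\tfrac12[A,A],\qquad\db h=F-A .
\]
The change of variables $\Theta_a\mapsto\Theta_a+h^a$ on the complex strip replaces $A$ by $A'$, where
\[
A'(\Theta+h)=A+\db h+A\cdot\partial_\Theta h=F+A\cdot\partial_\Theta h .
\]
The new form satisfies \eqref{MC}. Cauchy's estimates give $\|A'\|'\le C\delta^{-C}\|A\|^2$, provided $\delta^{-C}\|A\|$ is small.

After decreasing $c$ and truncating the cone further, the initial norm is as small as we wish. Iterating with $\delta=2^{-j}\delta_0$, the changes of variables converge uniformly to some $\Theta+h_\infty$, while $A\to0$. So the functions $Y_{\gamma_a}=\hat L_{\gamma_a}+ih^a_\infty$ are holomorphic on $\mathcal N$. The function $h_\infty$ and its $\Theta_a$-derivatives are exponentially small. By the Cauchy--Riemann equations, so are its other first derivatives at fixed $t$. Hence $(t,Y_{\gamma_a})$ is a chart on a smaller tube, and (1) holds.

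The difference of the two sides of (2) is now a closed, exponentially small, holomorphic relative form with zero periods. Its Laurent expansion gives an exponentially small holomorphic primitive. Moser's argument then corrects $Y$, holomorphically in $t$, so that (2) holds.

By (2), the difference of the two sides of (3) is a function of $t$ alone. It is periodic and exponentially small, since it equals $Y_{\gamma_a}-\hat L_{\gamma_a}$ up to the area of a thin cylinder. It is also holomorphic. Indeed, if $dt(\nu)=0$, we can add a fibrewise $(0,1)$-field to $\hat\nu$ so that it kills all $Y_{\gamma_b}$ and $\bar Y_{\gamma_b}$ near $\partial C'_a$. This lift preserves both $\varpi$ and the boundary circle, so it preserves the integral. Subtracting the difference from $Y_{\gamma_a}$ gives (3).
\end{proof}

\section{Wall-Crossing and the Integral Equation}

\subsection{Factorization of the Transition Maps}

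Let $u$ be a generic point near $u_0$. From now on $m_\vartheta$ is defined with $Z(u)$, and the \emph{phase} of $\gamma$ is $\arg Z_\gamma(u)$. The tubes for $u_0$ contain tubes for $u$, of uniform size.

The transition map between two charts of Proposition \ref{charts}, on a tube over a phase $\vartheta$, has a Laurent expansion
\begin{align}\label{formal}
S(Y)=Y+\sum_\gamma G_\gamma e^{Y_\gamma},\qquad G_\gamma\in\Hom(\Lambda,\C).
\end{align}
Cauchy's inequality gives $|G_\gamma|\le C\exp(rm_\vartheta(\gamma)-\delta r|\gamma|-cr)$ for some $\delta>0$ and all large $r$. Therefore $S$ is supported in
\[
K_\vartheta=\{\gamma\neq0:m_\vartheta(\gamma)\ge\delta|\gamma|\},
\]
and it is \emph{convergent}, meaning that $|G_\gamma|\le C^{|\gamma|}$.

Formal maps \eqref{formal} supported in a subsemigroup of $K_\vartheta$ form a pronilpotent group. By (2), the logarithm of a transition map is a symplectic vector field. Its terms with $\partial\gamma\neq0$ are the generators of the $\mathcal K^a_\gamma$. Its terms with $\partial\gamma=0$ make up the flux, which vanishes by (3). So $S$ lies in the closed subgroup generated by the $\mathcal K_\gamma^a$. We call the elements of this subgroup \emph{Hamiltonian}. Conversely, composing a chart with a convergent Hamiltonian map preserves (1)--(3) on a smaller tube, provided the map is supported in $K_\vartheta$ for both endpoints $\vartheta$ of the arc.

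The next lemma is a splitting lemma of a familiar kind; compare \cite{Fo,KS3}.

\begin{lem}\label{split}
Let $S$ be a convergent Hamiltonian map supported in a semigroup $K\subset K_\vartheta$. Suppose $K$ is the disjoint union of semigroups $K^+$ and $K^-$. Then $S=S^+\circ S^-$ uniquely, with $S^\pm$ supported in $K^\pm$. Both factors are Hamiltonian and convergent, with constants independent of the partition.
\end{lem}

\begin{proof}
A unique formal factorization exists, by induction on $m_\vartheta$, both in the full group and in the Hamiltonian subgroup. It remains to prove convergence. Use the Banach algebra norms
\[
\|G\|_\sigma=\sum|G_\gamma|e^{-rm_\vartheta(\gamma)+\sigma|\gamma|},\qquad1\le\sigma\le2 .
\]
For large $r$ we have $S=\mathrm{id}+G$ with $\|G\|_2$ as small as we wish. Split $G=G^++G^-$ according to the partition; this does not increase norms. Then
\[
(\mathrm{id}-G^+)\circ S\circ(\mathrm{id}-G^-)=\mathrm{id}+G',\qquad\|G'\|_{\sigma-\epsilon}\le C\epsilon^{-1}\|G\|_\sigma^2,
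\]
whenever $\|G\|_\sigma\le\epsilon/C$. Iterate with $\epsilon=2^{-j-2}$. The left and right products converge to maps near the identity, supported in $K^+$ and $K^-$. Their inverses are $S^+$ and $S^-$.
\end{proof}

Put $\vartheta_j=\vartheta_0+j\pi/4$ and $\phi_j=\vartheta_j-\pi/8$. Choose charts $Y^j$ over $[\vartheta_{j-1},\vartheta_j]$ for $j\in\Z/8$, and write $Y^{j+1}=S_j\circ Y^j$.

\begin{prop}\label{normal}
There is a unique choice of the charts, up to shrinking the tubes, for which each $S_j$ involves only charges with phase in $[\phi_j,\phi_{j+1})$.
\end{prop}

\begin{proof}
Factor $S_j=S^+\circ S^-$, where $S^+$ has the phases $\ge\phi_{j+1}$. These charges satisfy $m_{\vartheta_{j+1}}\ge m_{\vartheta_j}$, so they lie in $K_{\vartheta_{j+1}}$. We may thus replace $Y^{j+1}$ by $(S^+)^{-1}\circ Y^{j+1}$. This replaces $S_j$ by $S^-$ and $S_{j+1}$ by $S_{j+1}\circ S^+$.

Do this for $j=1,\dots,8$. Afterwards every $S_j$ except $S_9=S_1$ has phases $<\phi_{j+1}$. The phases of $S_9$ are less than $\vartheta_9+\pi/2<\phi_{12}$. Products and factorizations preserve upper bounds on phases. So two more steps, $j=9$ and $j=10$, give the upper bound for all $j$. Now do the same in the opposite direction with the phases $<\phi_j$. This gives the lower bounds and preserves the upper ones.

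Two solutions differ by maps $g_j$ supported in $K_{\vartheta_{j-1}}\cap K_{\vartheta_j}$, with $g_{j+1}=S_j'g_jS_j^{-1}$. The phases of $g_j$ are less than $\vartheta_{j+1}$. Applying the relation twice, those of $g_{j+2}$ are less than $\phi_{j+2}$. Applying it backwards from $g_{j+4}$, they are at least $\phi_{j+2}$. Hence every $g_j$ is the identity.
\end{proof}

Use these charts from now on. Each $S_j$ is uniquely a formal composition of maps $\mathcal K_\gamma^{a(\gamma;u)}$ in order of increasing phase. This defines the numbers $a(\gamma;u)$.

They form a spectrum. The first bound in \eqref{bounds} holds because $\gamma\in K_{\vartheta_j}$. Two applications of Lemma \ref{split} isolate the factor belonging to a single phase, with constants independent of that phase. Since $u$ is generic, this factor is exactly
\[
Y_\mu\mapsto Y_\mu+\sum a(\gamma;u)\langle\mu,\gamma\rangle e^{Y_\gamma},
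\]
which gives the second bound. By uniqueness in Proposition \ref{normal}, the involution of $\mathcal N$ exchanges $Y^j$ and $-\overline{Y^{j+4}}$. Hence $a(-\gamma;u)=\overline{a(\gamma;u)}$. All constants are uniform for $u$ near $u_0$, because we may start from the same charts for all such $u$.

\subsection{The Twistor Lines}

We return to the original manifold $X$ and the metric $\omega_R$. The manifold $\mathcal N$ was built from the equators $|\zeta|=1$ only. The next proposition shows that it contains the twistor lines for all $\zeta\in\C^*$.

\begin{prop}\label{lines}
For large $R$ and small $U'$ there is a holomorphic map $F$ from the part $X_{U'}\times\C^*$ of the twistor space to $\mathcal N$. It preserves $t$, $\varpi$ and the real structures, and
\[
\hat L\circ F=L+O(e^{-cR})\qquad\text{uniformly for }\zeta\in\C^* .
\]
\end{prop}

\begin{proof}
Write $\zeta=-se^{i\vartheta}$ and $Z_\vartheta=e^{-i\vartheta}Z_0$. Then $(X,\varpi_\zeta)$ is the member of the family with parameters $(RZ_\vartheta,0,-s)$. Consider the path $(R'Z_\vartheta,b',-s')$ on which $s'$ moves from $s$ to $1$ and $t$ stays fixed. It ends on the slice. By \eqref{pres}, parallel transport along it is an isomorphism of compact holomorphic symplectic manifolds. This defines $F$, which is smooth and compatible with the real structures. It takes $\partial/\partial\bar\zeta$ to a lift that kills $t$ and preserves $\varpi$. So it is holomorphic.

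For the estimate we may assume $s\le1$, by reality. Put $r=R(s+s^{-1})$. By \eqref{period} the path is
\[
R'=\frac{rs'}{1+s'^2},\qquad b'=2(Rs-R's')\im Z_\vartheta .
\]
The parameter $Z$ is only rescaled. So the velocity $\nu=d/ds'$ satisfies $|\nu|'\le|db'/ds'|\le Crs'$. Also $\rho\le2/s'$ and $R'\ge rs'/2$. By Lemma \ref{drift}(1), as long as the transported point stays in $M$, the total change of $\hat L$ is at most
\[
C\int_s^1re^{-crs'/2}\,ds'\le Ce^{-crs/2}\le Ce^{-cR/2}.
\]
The functions $r^{-1}\re\hat L_{\gamma_a}$ are fixed coordinates on the base along the path, so the point does stay in $M$. At the start of the path, $\hat L-L$ is given by $i(\Theta_{\gamma_a}-\theta_{\partial\gamma_a})$, which is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The integral equation.} The chart $Y^j$ extends to a tube over $[\phi_j,\phi_{j+1}]$ as $S_j^{-1}\circ Y^{j+1}$. For $\vartheta\in[\phi_j,\phi_{j+1})$ let $A_\vartheta$ be the factor of $S_j$ with phases in $[\phi_j,\vartheta)$, and put
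\[
Y^\vartheta=A_\vartheta\circ Y^j\circ F .
\]
By Lemma \ref{split} and Proposition \ref{lines}, $Y^\vartheta$ is holomorphic for $\arg(-\zeta)$ in a fixed neighbourhood of $[\phi_j,\phi_{j+1}]$. There $Y^\vartheta-L=O(e^{-cR})$, uniformly in $\vartheta$ and $\zeta$. Telescoping the ordered product gives
\begin{align}\label{tele}
Y^\vartheta_\mu=Y^{\phi_j}_\mu+\sum_{\phi_j\le\arg Z_\gamma(u)<\vartheta}a(\gamma;u)\langle\mu,\gamma\rangle\exp Y_\gamma^{\arg Z_\gamma(u)} .
\end{align}
The terms are bounded by $e^{(C-cR\rho)|\gamma|}$, so this formal identity holds for the functions themselves.

Let $\mathcal Y(x,\zeta)=Y^{\arg(-\zeta)}(x,\zeta)$. By \eqref{tele}, it is holomorphic in $\zeta$ apart from an absolutely summable family of jumps along the rays $\ell_\gamma$. By the Plemelj formula, the sum of integrals in \eqref{gmn}, evaluated on $e^{\mathcal Y}$, has the same jumps. Subtracting this sum from $\mathcal Y-L$ leaves a bounded holomorphic function on $\C^*$, hence a constant. The constant is small, vanishes on $W^*$, and is imaginary by reality.

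We can therefore absorb the constant by moving $x$ to a nearby point $\Psi(x)$ of the same fibre. Cauchy's estimates bound the H\"older norms, so uniqueness in Lemma \ref{contr} gives
\[
\mathcal Y(x,\zeta)=\log\cX(\Psi(x),\zeta).
\]
For fixed $\zeta$ with $|\zeta|=1$, both $\mathcal Y$ and $\log\cX$ are local coordinates, so $\Psi$ is smooth. By Proposition \ref{charts}(2), $\varpi_\zeta$ is the pullback under $\Psi$ of the right side of \eqref{metric}.

\emph{The map $\Psi$ is the inverse of $\Phi$.} Let $\Upsilon=(i\theta+I(0))\circ\Psi$ be the constant term of $\mathcal Y$ at $\zeta=0$. Put $D=\Upsilon-i\theta$, a function with values in $\Hom(\Lambda,\C)$. The forms $\varpi_\zeta$ and $\varpi_\zeta^{sf}$ have the same residue at $\zeta=0$. Hence
\[
\sum_k(D_{w_k}dZ_{v_k}-D_{v_k}dZ_{w_k})
\]
is closed. It is a combination of differentials of base coordinates, so its coefficients are constant on fibres. This says that $D-\Av D$ takes values in the Lagrangian subspace $H\subset\Hom(\Lambda,\C)$ of $J$-linear functionals.

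We claim $\Av D=0$. Suppose $\partial\gamma_a=dv_1$ with $d$ a positive integer. Proposition \ref{charts}(3) and Stokes' theorem give
\[
\int_{C_a(x)}\varpi_\zeta=\frac1{2\pi i}\int_{\partial C_a(x)}\sum_k\mathcal Y_{v_k}\,d\mathcal Y_{w_k},
\]
where the basis is lifted to $\Gamma_\Q$ using the $\gamma_a$. Take the constant term at $\zeta=0$. The term quadratic in $D$ vanishes, because the Liouville form is exact on a translate of $H$. What remains says that $i(\Theta_{\gamma_a}-\theta_{\partial\gamma_a})$ is the mean of $D_{\partial\gamma_a}$ over the orbit. Our normalization of the angles then gives $\Av D_{v_1}=0$. The other basis vectors are treated in the same way.

So $D$ is $J$-linear, that is, $\im D_v=-\re D_{Jv}$. Equivalently $\theta_v=(\theta_v+I_{Jv}(0))\circ\Psi$, so $\Phi\circ\Psi=\mathrm{id}$. This proves \eqref{metric} and part (1).

\emph{Uniqueness.} Let $K_0$ be the modified Bessel function, and put
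\begin{align}\label{h}
h_a=\sum_\gamma a(\gamma)K_0(2R|Z_\gamma(u)|)\,e^{i\theta_{\partial\gamma}}\qquad\text{on }X_u .
\end{align}
Since $\int_{\ell_\gamma}e^{L_\gamma}d\zeta/\zeta=2K_0(2R|Z_\gamma|)e^{i\theta_{\partial\gamma}}$ on $X_u$, the first iterate of \eqref{gmn} has $I_v(0)=-\xi_vh_a/4\pi^2$. Restricting \eqref{metric} to $X_u$ and letting $\zeta\to0$ gives
\[
\Phi^*\omega|_{X_u}=\frac1{2\pi}\sum_k\big(d\theta_{v_k}\wedge d\theta_{w_k}-dI_{v_k}(0)\wedge dI_{w_k}(0)\big).
\]
By \eqref{Phi}, the part of $(\omega-\omega^{sf})|_{X_u}$ that is linear in $a$ is therefore
\begin{align}\label{lin}
\frac1{4\pi^2}\,d(dh_a\circ J)=-\frac i{2\pi^2}\,\partial\db h_a .
\end{align}
Suppose two different spectra $a,a'$ satisfy \eqref{metric}. Let $m$ be the least value of $|Z_\gamma(u)|$ at which they differ. The contraction in Lemma \ref{contr} has constant $O(e^{-cR})$. So on $X_u$ the two solutions differ by the first iterate for $a-a'$, up to $O(e^{-(2m+c)R})$ with all angular derivatives. Both give the same metric, so $\partial\db h_{a-a'}=O(e^{-(2m+c)R})$. But $K_0(2Rm)\asymp R^{-1/2}e^{-2Rm}$, and the charges with $|Z_\gamma(u)|=m$ have distinct boundaries. This is a contradiction.

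\emph{Wall-crossing.} By uniqueness, the spectrum does not depend on the choice of $\vartheta_0$ or of the initial charts. Choose $\vartheta_0$ so that no $\phi_j$ is the argument of a nonzero $Z_\gamma(u_0)$. The map $A_\Sigma(u)$ is obtained from fixed transition maps by finitely many products and factorizations, along the phases $\phi_j$ and the sides of $\Sigma$. A given coefficient depends only on the positions of finitely many $Z_\gamma(u)$ relative to these rays. These positions are constant for $u$ near $u_0$, which proves (2).

\emph{Nonvanishing.} If the spectrum were zero, then $\omega=\omega^{sf}$ on an open set, and the $\xi_v$ would be local Killing fields. On a simply connected real analytic Riemannian manifold such fields extend globally \cite{No}. But $X$ has no Killing fields. This proves (3).
\end{proof}

\subsection{The Leading Correction}

\begin{cor}
Let $u$ be generic, and let $m(u)>0$ be the least $|Z_\gamma(u)|$ with $a(\gamma;u)\ne0$. Then
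\begin{align*}
\omega_R|_{X_u}=\omega^{sf}|_{X_u}-\frac i{2\pi^2}\,\partial\db\sum_\gamma a(\gamma;u)K_0(2R|Z_\gamma(u)|)\,e^{i\theta_{\partial\gamma}}+O(R^Ce^{-4Rm(u)}).
\end{align*}
Moreover, $R^{-1}\log\sup_{X_u}|\omega_R-\omega_R^{sf}|$ converges to $-2m(u)$.
\end{cor}

\begin{proof}
At points of $X_u$, the solution $I$ and each of its derivatives are $O(R^Ce^{-2Rm(u)})$. This gives the upper bound in the limit, and the formula follows from \eqref{lin}. The terms with $|Z_\gamma(u)|=m(u)$ are distinct Fourier modes, which gives the lower bound.
\end{proof}

For a very general fibration, the spectrum is also independent of the K\"ahler class, up to phases.

\begin{cor}
Suppose no nonzero rational class in $f^\perp/\R f$ is orthogonal to $\Omega$. Let $\kappa,\kappa'$ be K\"ahler classes with the same restriction to the fibres. Then their spectra differ by a unitary character of $\Gamma$.
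\end{cor}

\begin{proof}
Here $W=V$, so $\kappa'\equiv E_bg$ modulo $f$ for some $b\in W$ orthogonal to $\Pi$. The metrics for $\kappa'$ are the members $(RZ_0,b)$ of the same family. Section 4.2 applies to them with the same charts and the same maps $S_j$. The only change is that $e^{L_\gamma}$ is multiplied by $e^{i\beta(b)}$, where $\beta$ is the component of $\gamma$ in $W^*$.
\end{proof}

\begin{rmk}\label{last}
A disc in the class $\gamma$ that is holomorphic on the equator of the twistor family has area $2R|Z_\gamma|$ for $\omega_R$; compare \cite{L2}. So the exponents in the expansion of the metric have exactly the form of disc areas, and the coefficients obey the same wall-crossing formula as the disc counts of \cite{L3}. We expect that, for a very general fibration and up to a unitary character, $a(\gamma;u)$ is a reduced open Gromov--Witten invariant, and hence satisfies a multiple cover formula with weights $\pm1/d^2$. The argument above does not examine the singular fibres and does not prove this.
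\end{rmk}

\end{document}
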